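# Asymptotic number of nodal domains in a three-dimensional microwave billiard with translational symmetry and thin rods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal law for the number of nodal domains holds for individual TM modes of a fixed microwave cavity with translational symmetry. The cavity is obtained from one of arbitrary cross-section by inserting thin conducting rods of arbitrarily small total perimeter, arbitrarily close to the sidewall. Let $\aleph_N$ be the number of nodal domains on a cross-section, where $N$ is the two-dimensional level number. Along a set of levels of upper density one, the wave functions converge locally to Berry's random wave and $\aleph_N/N$ converges to the Nazarov–Sodin constant. No random wave or percolation hypothesis is used.

---

In this paper we prove that any cavity with translational symmetry can be modified near its sidewall so that the nodal counts of its TM modes follow the universal law, with the exact constant. The modified cross-section is a single bounded plane domain with Dirichlet boundary conditions, and the law concerns its individual eigenfunctions.

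Blum, Gnutzmann and Smilansky [1] proposed nodal counts as a test of quantum chaos. Using a percolation model for Berry's random wave [2], Bogomolny and Schmit [3] predicted $\aleph_N/N\to0.0624$. Savytskyy *et al.* [4] measured the TM modes of a rough half-circular 3D cavity and extrapolated the value $0.059\pm0.029$ from 27 states with $N\le65$.

The random wave $F$ is the centred Gaussian field on $\mathbb R^2$ with covariance $J_0(|x-y|)$. Nazarov and Sodin [5] proved that its mean number of nodal domains inside a disc of radius $R$ is $(\nu+o(1))R^2/4$, with $\nu>0$. Simulations give $\nu\simeq0.0589$ [6].

Much less is known for actual eigenfunctions. For Sinai-type billiards, Jung and Zelditch [7] proved that $\aleph_N\to\infty$ along a sequence of density one. Berry's conjecture was given a precise form in [8,9], and Ingremeau [8] deduced the nodal law from it in analytic domains. The law is known for suitable eigenfunctions of the square torus [10]; for local limits in integrable billiards see [11]. Gaussian eigenvectors have been established for random regular graphs and for a grid perturbed by a full random matrix [12]. Apart from arithmetic examples, which rest on explicit degenerate eigenfunctions, we know of no fixed plane billiard for which the law has been proved on a set of levels of positive upper density.

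In the cavity $\Omega\times[0,h]$ the TM modes have $E_z=\psi_N(x)\cos(p\pi z/h)$, $p=0,1,\dots$, where
$$-\Delta\psi_N=k_N^2\psi_N,\qquad \psi_N\in H^1_0(\Omega),\qquad \int_\Omega\psi_N^2=|\Omega|. \tag{1}$$
The $\psi_N$ are real, orthogonal and ordered by eigenvalue. The index $N\sim|\Omega|k_N^2/4\pi$ corresponds to the level number $N_\perp$ of [4], and $\aleph_N$ is the number of nodal domains of $\psi_N$.

**Theorem.** *Let $\Omega_0\subset\mathbb R^2$ be bounded, open and connected, and let $\varepsilon>0$. There are countably many disjoint closed discs in $\Omega_0$, lying within distance $\varepsilon$ of $\partial\Omega_0$ and of total perimeter less than $\varepsilon$, with the following property. The complement $\Omega$ in $\Omega_0$ of the closure of their union is connected, and there are integers $M_j\to\infty$ such that, for every choice of the basis (1),*
$$\frac1{M_j}\sum_{N\le M_j}\Big|\frac{\aleph_N}{N}-\nu\Big|\longrightarrow0. \tag{2}$$
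*Along a set of levels of upper density one, $\aleph_N/N\to\nu$ and the field $r\mapsto\psi_N(x+r/k_N)$, with $x$ uniform in $\Omega$, converges in law to $F$.*

We first reduce the nodal law to Gaussian local statistics. We then show that a weak random potential in an arbitrarily small disc makes most modes Gaussian in the rest of an ergodic billiard. Finally we replace such potentials by rods, one frequency range after another.

A *test operator* is a finite sum with real coefficients,
$$Af(x)=\sum_a c_af(x+r_a/k),\qquad \kappa=\sum_{a,b}c_ac_bJ_0(|r_a-r_b|).$$
Functions are extended by zero. When $A$ acts on an eigenfunction, $k$ is its wave number unless stated otherwise. Put
$$\mathcal D_A(\psi)=\Big|\frac1{|\Omega|}\int_\Omega e^{iA\psi}dx-e^{-\kappa/2}\Big|.$$
The first lemma extends the implication in [8] to arbitrary boundaries.

**Lemma 1.** *Let $\Omega$ be bounded and open. Suppose that, along a sequence $N\to\infty$, $\mathcal D_A(\psi_N)\to0$ for all $A$ with rational $c_a,r_a$. Then $F_x(r)=\psi_N(x+r/k_N)$ converges in law to $F$, and $\aleph_N/N\to\nu$.*

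*Proof.* With probability tending to one, $F_x$ solves $\Delta F_x+F_x=0$ in any fixed disc. Its mean square is at most one. Elliptic estimates give tightness in $C^1$ on discs, and the hypothesis identifies the limit.

Let $\Theta(f)$ be the reciprocal of the area of the nodal domain of $f$ containing the origin. The Faber–Krahn inequality gives $\Theta(F_x)\le1$, and
$$\aleph_N=k_N^2|\Omega|\,\mathbb E\,\Theta(F_x).$$
Consider $\int_{|r|<R}\Theta(F(r+\cdot))\,dr$. Each domain inside the disc contributes one. Each domain meeting the circle contributes at most one, and by Rice's formula their mean number is $O(R)$. Hence $\mathbb E\,\Theta(F)=\nu/4\pi$, and unbounded domains contribute zero to this mean.

Thus the domain of $F$ at the origin is almost surely either bounded or of infinite area. Also, zero is almost surely a regular value of $F$. In both cases $\Theta$ is continuous at $F$ under local $C^1$ convergence. Weyl's law completes the proof. ∎

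Now let $Q$ be a connected polygon of unit area, possibly with polygonal holes, whose billiard flow is ergodic. Fix a disc $B\Subset Q$ and a number $L>1$. Choose $\chi,\chi_1\in C_c^\infty(B;[0,1])$ such that $\chi\ne0$ and $\chi_1=1$ on an open disc containing $S=\operatorname{supp}\chi$. Choose a smooth real radial function $m\neq0$ supported in $1/2\le|\zeta|\le1$. For large $K$ define, with Dirichlet conditions,
$$H_1=-\Delta+K^{7/4}\chi_1,\qquad H=H_1+V,\qquad V=\sqrt s\,\chi^2\,m(D/K)\mathsf w,\qquad s=\gamma K. \tag{3}$$
Here $D=-i\nabla$ and $\mathsf w$ is real white noise. The smooth term serves only to make the total potential nonnegative.

**Proposition.** *Let $\gamma=\gamma(K)\to0$ sufficiently slowly. For every open $U\Subset Q\setminus\overline B$ and every test operator $A$,*
$$\sup\ K^{-2}\sum_{K\le k_N\le LK}\Big|\int_Ue^{iAu_N}dx-|U|e^{-\kappa/2}\Big|\longrightarrow0$$
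*in probability. The supremum is over all real orthonormal eigenbases $Hu_N=k_N^2u_N$.*

We begin with the deterministic operator $H_1$. Let $E=k^2$ with $K\le k\le LK$, and let $\Pi(\tau)$ be the spectral projector of $H_1$ on $[E-\tau,E+\tau]$. All estimates are uniform in $k$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms.

Call a point of $\overline Q$ *flat* if it is not a vertex and $\chi_1$ is constant near it. Near a side, continue functions by odd reflection. Let $\theta$ be a smooth cutoff in a disc of flat points, and put there
$$E_*=E-K^{7/4}\chi_1,\qquad \omega_\tau(\xi)=1+\big||\xi|^2-E_*\big|/\tau.$$
Commuting $\theta$ with $\Delta$ gives $\|\omega_\tau(D)\theta\Pi(\tau)\|\le C$ for $\tau\ge K$. Since $\int\omega_\tau^{-2}d\xi\le C\tau$, we obtain, on compact sets of flat points,
$$\Pi(\tau)(x,x)\le C\tau\qquad(\tau\ge K). \tag{4}$$

If $T=\Pi(\tau)T\Pi(\tau)$ and $\rho(x)=(\theta T\theta)(x+a,x)$, the Cauchy–Schwarz inequality in Fourier space gives, for any set $Z$,
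$$\int_Z|\hat\rho|^2d\zeta\le C\|T\|_2^2\sup_{\zeta\in Z}I_\tau(\zeta),\qquad I_\tau(\zeta)=\int\frac{d\xi}{\omega_\tau(\xi)^2\,\omega_\tau(\xi-\zeta)^2}. \tag{5}$$
We use two standard facts about intersecting annuli:
$$I_\tau(\zeta)\le C\frac{\tau^2}{K^2}\quad\Big(\frac K2\le|\zeta|\le K\Big),\qquad \lim_{R\to\infty}\limsup_{K\to\infty}\sup_{|\zeta|>R}\frac{I_K(\zeta)}K=0. \tag{6}$$
For the first, use $|\xi|^2$ and $|\xi-\zeta|^2$ as coordinates where both are within $cK^2$ of $E_*$. The Jacobian there is at least $cK^2$. Elsewhere one factor is at most $C\tau/K^2$ and the other has integral at most $C\tau$. For the second, the region where either weight exceeds $b$ contributes $O(K/b)$. The rest is the intersection of two annuli of width $O(b)$, which has area $O_b(K/R+\sqrt K)$.

We also use semiclassical measures [13]. A sequence $T=\Pi(K)T\Pi(K)$ bounded in trace norm has a subsequence along which $\operatorname{tr}(a(x,D/k)T)\to\int a\,d\mu$. Here $\mu$ is a measure on positions $x$ other than vertices and on unit directions $e$. The measure of $i[H_1,T]/2k$ is $e\cdot\nabla_x\mu$, because the potential contributes $O(K^{-1/4})$. By odd reflection this identity also holds across the sides. Densities refer to $dx\,de$, with $\int de=1$.

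**Lemma 2.** *Fix $0<\gamma<1$. The following hold for large $K$, with $C$ independent of $\gamma$.*

*(a) For $\tau\ge\gamma K$, $\operatorname{rank}\Pi(\tau)\le C\tau$, and $\Pi(\tau)(x,x)\le C\tau$ on $S$.*

*(b) For $\gamma K\le\tau\le K^2$, the kernel of $(1-\Pi(\tau))(H_1-E)^{-1}$ is bounded on $S\times S$ by $C\big(1+\log_+\frac1{K|x-y|}\big)$.*

*(c) For $\gamma K\le\tau\le K$, the semiclassical measures of $\Pi(\tau)/\tau$ have density at most $C$, and no mass escapes to the vertices.*

*Proof.* For $\gamma K\le\tau\le K^2$ let $G=(H_1-E-i\tau)^{-1}$ and $G_0(x,y)=\frac i4H_0^{(1)}(\sqrt{E_*+i\tau}\,|x-y|)$. We claim that $G-G_0\to0$ uniformly on $S\times S$.

Take $\theta=1$ near $S$, supported where $\chi_1=1$, and put $f_y=[\Delta,\theta]G_0(\cdot,y)$. Then, using (4),
$$(G-G_0)(x,y)=\langle G^*\delta_x,f_y\rangle,\qquad \|G^*\delta_x\|\le C_\gamma K^{-1/2},\qquad \|f_y\|\le CK^{1/2}e^{-c\tau/K}.$$
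It therefore suffices to consider sequences with $\tau/k\to t\in(0,\infty)$, $x\to x_0$ and $y\to y_0$.

Away from $x_0$ and the vertices, the same commutator calculation shows that the measure of $K^{1/2}G^*\delta_x$ satisfies $e\cdot\nabla\mu=t\mu$. This measure is finite, so it is carried by points whose forward orbit meets $x_0$ or a vertex. The measure of $K^{-1/2}f_y$ lies on the rays leaving $y_0$ and is absolutely continuous in their direction. By unfolding, only countably many of these rays later meet $x_0$ or a vertex. The two measures are mutually singular, so the scalar product tends to zero. This proves the claim.

In particular $\operatorname{Im}G(x,x)\le1$ on $S$. For real $\lambda$,
$$\mathbf 1_{|\lambda|\le\tau}\le2\tau\operatorname{Im}\frac1{\lambda-i\tau},\qquad \Big|\frac{\mathbf 1_{|\lambda|>\tau}}\lambda-\operatorname{Re}\frac1{\lambda-i\tau}\Big|\le\operatorname{Im}\frac1{\lambda-i\tau}.$$
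These inequalities give (b) and, together with (4), the diagonal bound in (a).

Next consider $\Pi(K)$. At a small distance $d\ge1/K$ from a vertex, the proof of (4) with a cutoff of radius $cd$ gives $\Pi(K)(x,x)\le CK/d$. For $d<1/K$ the same bound follows from the heat kernel estimate $\Pi(K)(x,x)\le CK^2$. Thus a $d$-neighbourhood of the vertices carries trace $O(Kd)$.

Let $q=\max(K,\operatorname{rank}\Pi(K))$. At flat points,
$$\|a(x,D/k)\theta\Pi(K)\|_2^2\le C\|a(x,D/k)\omega_K(D)^{-1}\|_2^2\le CK\Big(\int|a|^2dx\,de+o(1)\Big).$$
So the measure of $\Pi(K)/q$ has density at most $C\lim K/q$ there. It is invariant, and every ray leaves $\operatorname{supp}\chi_1$, so this bound holds everywhere. Hence $q\le CK$.

For $\gamma K\le\tau\le K$, the measure of $\Pi(\tau)/\tau$ is now invariant with bounded density. By ergodicity the density is constant, and the diagonal bound on $S$ bounds this constant. This proves (c) and the rank bound for $\tau\le K$. For $K<\tau\le K^2/2$, add the bounds for windows of width $K$, which hold at all energies comparable to $K^2$. For larger $\tau$ use the heat kernel. ∎

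The next lemma is a form of quantum ergodicity with strong convergence in position.

**Lemma 3.** *Fix $n$, $R$ and a compact set $Q'$ of interior flat points, and let $P=\Pi(2^ns)$. Then*
$$\lim_{\gamma\to0}\limsup_{K\to\infty}\ \sup\ s^{-1}\big\|T(x+r/k,x)-J_0(|r|)\operatorname{tr}T\big\|_{L^2(Q')}=0, \tag{7}$$
*where the supremum is over $k$, $|r|\le R$ and $T=PTP$ with $\|T\|\le1$.*

*Proof.* We may assume that $T$ is Hermitian. Fix $\gamma<2^{-n}$ and take a sequence realizing the upper limit, with $r\to r_\gamma$. We have
$$-P\le T\le P,\qquad -2^{n+1}sP\le i[H_1,T]\le2^{n+1}sP.$$
By Lemma 2(c), a subsequence of $T/s$ has a limiting density $g_\gamma$ with
$$|g_\gamma|\le C_n,\qquad |e\cdot\nabla g_\gamma|\le C_n\gamma,\qquad \operatorname{tr}T/s\to\int g_\gamma\,dx\,de.$$
Since $\|T\|_2^2\le CK$, (5) and (6) show that the functions $T(x+r/k,x)/s$ are precompact in $L^2(Q')$. They therefore converge strongly to their weak limit $\int g_\gamma e^{ir_\gamma\cdot e}de$.

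Now let $\gamma\to0$. Every weak limit of $g_\gamma$ is invariant, hence constant. The velocity averaging lemma [14] states that, if $g_\gamma$ and $e\cdot\nabla g_\gamma$ are bounded in $L^2$, their angular averages $\int g_\gamma\varphi(e)\,de$ are precompact in $L^2_{\rm loc}$ for bounded $\varphi$. Thus these averages converge strongly along subsequences, which gives (7). ∎

From now on $\gamma(K)\ge K^{-1/2}$ tends to zero so slowly that Lemma 2(a,b) remain valid and the norm in (7) is $o(s)$ for every fixed $n,R,Q'$. A diagonal argument provides such a choice.

We next reduce $H$ to a finite matrix. Put
$$\Pi_j=\Pi(2^js),\qquad P_0=\Pi_0,\qquad P_j=\Pi_j-\Pi_{j-1},\qquad R_j=P_j(H_1-E)^{-1}\quad(j\ge1),$$
$$\mathcal S(T)=\mathbb E[VTV],\qquad \Sigma_n=\sum_{j>n}\mathcal S(R_j).$$
The kernel of $\mathcal S(T)$ is $s\chi(x)^2\chi(y)^2K^2\mathcal R(K(x-y))T(x,y)$, where $\widehat{\mathcal R}=m^2$. Schur's test and Lemma 2(b) give
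$$\|\mathcal S(T)\|\le Cs\sup_{x\in S}T(x,x)\quad(T\ge0),\qquad \|\Sigma_n\|\le Cs. \tag{8}$$
When $2^ns>K^2$, the second bound follows instead from $\|\mathcal S(T)\|\le CsK^2\|T\|$. From (5) and (6),
$$\mathbb E|\operatorname{tr}(VT)|^2\le Cs\,4^j\|T\|_2^2\qquad(T=\Pi_jT\Pi_j). \tag{9}$$

**Lemma 4.** *There is an event $\mathcal G$, of probability tending to one, on which $0\le K^{7/4}\chi_1+V\le2K^{7/4}$ and the following holds for all integers $E\in[K^2,L^2K^2]$ and all $n$ larger than a constant. Put*
$$X=\Pi_n(H_1-\Sigma_n+V)\Pi_n.$$
*If $Hu=E'u$, $\|u\|=1$ and $|E'-E|\le s$, then some $v\in\operatorname{ran}\Pi_n$ satisfies*
$$\|u-v\|+s^{-1}\|(X-E')v\|\le C2^{-n/20}. \tag{10}$$

*Proof.* The bound on the potential follows from Gaussian tails, since $\|V\|_\infty\le CK^{3/2}\sqrt{\log K}$ with probability tending to one.

Let $Y_j=VR_jV-\mathcal S(R_j)$. We first show that, with probability tending to one, for all $E$ and $l\le j$,
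$$\|\Pi_jV\Pi_j\|\le Cs2^{0.6j},\qquad \|\Pi_lY_j\Pi_l\|\le Cs2^{0.5l-0.4j}. \tag{11}$$
For a centred Gaussian matrix $Y$ of size at most $e^{Cp}$, $p\ge2$, let $\sigma^2=\max(\|\mathbb EYY^*\|,\|\mathbb EY^*Y\|)$. Let $\mathsf v^2$ be the norm of the covariance matrix of its entries. The noncommutative Khintchine inequality, the bound of Bandeira, Boedihardjo and van Handel [15], and Gaussian concentration give
$$(\mathbb E\|Y\|^p)^{1/p}\le C\min\{\sigma\sqrt p,\ \sigma+\mathsf v\,p^{3/2}\}. \tag{12}$$
Take $p=j+\log K$. If $2^j>K^{1/10}$, then $p\le Cj$ and we use the first bound. Otherwise $4^jp^3\le s$ and we use the second.

For $Y=\Pi_jV\Pi_j$, (8) and (9) give $\sigma\le Cs2^{j/2}$ and $\mathsf v\le C\sqrt s\,2^j$. So its $L^p$ norm is at most $Cs2^{j/2}\sqrt{j+1}$.

Let $V'$ be an independent copy of $V$. Jensen's inequality, applied to the independent pair $(V\pm V')/\sqrt2$, bounds the $L^p$ norm of $\Pi_lY_j\Pi_l$ by twice that of $\Pi_lVZ$, where $Z=R_jV'\Pi_l$. We already know that $Z$ has $L^p$ norm at most $C2^{-j/2}\sqrt j$.

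For $x\in S$ we have $\|R_j\delta_x\|^2\le C/(2^js)$. Hence the Gaussian vector $Z^*\delta_x$ has mean square norm at most $Cs2^{l-j}$ by (8), and variance at most $C2^j$ in any direction by (9). The map $x\mapsto R_j\delta_x$ has Lipschitz constant at most $e^{Cp}$. Gaussian concentration on a grid of $e^{Cp}$ points therefore shows, in both ranges of $j$, that $\sup_S\|Z^*\delta_x\|$ has $L^p$ norm at most $C\sqrt{js2^{l-j}}$.

Conditionally on $V'$, the matrix $\Pi_lVZ$ has
$$\sigma\le C\sqrt s\sup_S\|Z^*\delta_x\|+Cs2^{l/2}\|Z\|,\qquad \mathsf v\le C\sqrt s\,2^j\|Z\|.$$
By (12) its $L^p$ norm is at most $Cjs2^{(l-j)/2}$. Markov's inequality, with failure probability $e^{-10p}$, and a sum over $E,j,l$ prove (11).

The rest is deterministic, and we use energy units in which $s=1$. Put $\delta=E'-E$, $u_j=P_ju$ and $t_j=\Pi_jV(1-\Pi_j)u$. The eigenvalue equation gives
$$u_j=-R_j(V\Pi_ju+t_j-\delta u). \tag{13}$$
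Insert this in $t_n=\Pi_nV\sum_{j>n}u_j$ and sum the terms $\mathcal S(R_j)$ first. We obtain
$$q_n:=t_n+\Pi_n\Sigma_n\Pi_nu=-\Pi_n\sum_{j>n}\big[\Sigma_{j-1}u_j+Y_j\Pi_ju+VR_j(t_j-\delta u)\big]. \tag{14}$$

Let $\beta=\sup_{j\ge n_0}2^{-0.2j}\|t_j\|$, which is finite because $V$ is bounded. By (11) and (13), for $j\ge n_0$,
$$\|u_j\|\le\min\{1,\ C2^{-0.4j}+C\beta2^{-0.8j}\}.$$
Hence $\|u_j\|\le b2^{-0.4j}$ for all $j$, where $b=C_{n_0}(1+\sqrt\beta)$. Expand $\Pi_ju=\sum_{l'\le j}u_{l'}$ in (14), and use (8) and (11). For $l\le n$ and $n\ge n_0$ this gives
$$\|\Pi_lq_n\|\le Cb\big(2^{0.5l-0.4n}+2^{-0.3n}\big)+C(1+\beta)2^{-0.2n}.$$
Taking $l=n$ yields $\beta\le Cb+C\beta2^{-0.4n_0}$. For a large fixed $n_0$ this implies $\beta\le C$. Therefore
$$\|u_j\|\le C2^{-0.4j},\qquad \|\Pi_lq_n\|\le C\big(2^{0.5l-0.4n}+2^{-0.2n}\big).$$

Finally, $(X-E')\Pi_nu=-q_n$. Put $v=\Pi_nu+v'$ with $v'=\sum_{n/2<l\le n}R_lq_n$, so that $\|v'\|\le C2^{-0.65n}$. Then
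$$(X-E')v=-\Pi_{\lfloor n/2\rfloor}q_n+\Pi_n(V-\Sigma_n-\delta)v',$$
and (10) follows from (8) and (11). ∎

We now turn to Gaussian statistics. Fix $n$, $U$ and $A$, with $k=\sqrt E$ in $A$. Let $P=\Pi_n$ and let $\mathcal W$ be its real range. For $v\in\mathcal W$ define
$$\Phi(v)=\int_Ue^{iAv}dx,\qquad \Psi(v)=PA^*(\mathbf 1_Ue^{iAv})-i\kappa\Phi(v)v.$$
For unit vectors,
$$\langle v,\Psi(v)\rangle=\int_U(Av-i\kappa)e^{iAv}dx. \tag{15}$$
This is the error in Stein's identity for a Gaussian variable of variance $\kappa$. On the unit ball, $\|\Psi\|\le C$ with $C$ independent of $n$.

The key step is that $\Psi$ takes few essentially different values. By (15), a wave that violates Stein's identity must then overlap one of a small family of fixed waves. The counting by Gaussian shifts used below comes from the proof of the dual Sudakov inequality; see also Latała [16].

**Lemma 5.** *For each $\eta>0$, the image under $\Psi$ of the unit ball of $\mathcal W$ has an $\eta$-net of cardinality $e^{o(s)}$.*

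*Proof.* Let $\phi$ be supported in $U$, with $|\phi|\le1$. By (7), for every $T=PTP$ with $\|T\|\le1$,
$$\operatorname{tr}(TA^*\phi A)=\kappa\operatorname{tr}T\int\phi+o(s).$$
By duality, $PA^*\phi AP-\kappa(\int\phi)P$ has trace norm $o(s)$. Its operator norm is bounded, so its squared Hilbert–Schmidt norm is also $o(s)$, uniformly in $\phi$.

Apply this with $\phi=\mathbf 1_Ue^{iAv}$. The derivative of $\Psi$ is $i$ times this operator plus the rank-one term $-i\kappa\,v\otimes d\Phi$. Hence, for every $v\in\mathcal W$,
$$\|d\Psi(v)\|_2^2\le o(s)+C\|v\|^2.$$

Let $g$ be a Gaussian vector in $\mathcal W$ with covariance $P/s$, and fix $b>0$. By Lemma 2(a), $\mathbb E\|g\|^2\le C_n$. The Gaussian Poincaré inequality shows that $\Psi(v+bg)$ and $\Phi(v+bg)$ have total variance $o(1)$, uniformly for $\|v\|\le1$.

By (7) with $T=P$, the variance of $Ag(x)$ equals $\kappa\operatorname{tr}P/s+o(1)$ in $L^2(U)$. Put $\lambda=\exp(-b^2\kappa\operatorname{tr}P/2s)$, which is bounded below. Averaging the exponential over $g$ gives
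$$\mathbb E\Phi(v+bg)=\lambda\Phi(v)+o(1),\qquad \mathbb E\Psi(v+bg)=\lambda\Psi(v)+o(1).$$
Thus, for large $K$, the vector $v+bg$ lies with probability at least $1/2$ in
$$\mathcal U_v=\{w\in\mathcal W:\|\lambda^{-1}\Psi(w)-\Psi(v)\|<\eta/2\}.$$
The density of $v+bg$ with respect to $bg$ has second moment $e^{s\|v\|^2/b^2}$. By Cauchy–Schwarz, $\mathbb P(bg\in\mathcal U_v)\ge\frac14e^{-s/b^2}$.

The sets $\mathcal U_v$ belonging to $\eta$-separated values of $\Psi$ are disjoint. So there are at most $4e^{s/b^2}$ such values. Since $b$ is arbitrary, the lemma follows. ∎

*Proof of the Proposition.* Choose an eigenbasis of $H$ measurably, and fix $0<\epsilon<1$. Call an eigenfunction $u$ with wave number in $[K,LK]$ *bad* if $|\int_U(Au-i\kappa)e^{iAu}|>\epsilon$. We claim that the expected number of bad eigenfunctions on $\mathcal G$ is $o(K^2)$.

Suppose instead that it is at least $\epsilon_1K^2$ along a sequence, with $0<\epsilon_1<1$. Fix a small $\eta>0$. Some interval $[E-\eta s,E+\eta s]$ with integer centre then contains, in expectation on $\mathcal G$, at least $\epsilon_1\eta s/L^2$ bad eigenfunctions. Choose $n$ so large that $C2^{-n/20}\le\eta^{3/2}/2$ in (10). On the range of $P$ put
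$$G=(X-E-i\eta s)^{-1},\qquad \mathcal L=\eta s\operatorname{Im}G,\qquad \alpha=\mathbb E\operatorname{tr}G,$$
and extend $\mathcal L$ by zero. Then $0\le\mathcal L\le1$. By (10), on $\mathcal G$ every eigenfunction in the interval satisfies
$$\|\mathcal Lu-\ell_uu\|\le\sqrt\eta\quad\text{for some }\ell_u\in[1/2,1]. \tag{16}$$
Each of them contributes at least $1/4$ to $\operatorname{tr}\mathcal L$. Hence $\operatorname{Im}\alpha\ge\epsilon_1/4L^2$.

We now compute $\mathbb EG$ by the usual self-consistent equation. For contractions $T=PTP$ and $T'=PT'P$, (7), Lemma 2(a) and the decay of $\mathcal R$ give
$$\operatorname{tr}(T'\mathcal S(T))=c_ks\operatorname{tr}T\operatorname{tr}T'+o(s^3),$$
where
$$c_k=\int\chi^4dx\iint m\big(k(e-e')/K\big)^2de\,de'\ge c>0.$$
By duality, $\|P\mathcal S(G)P-c_ks(\operatorname{tr}G)P\|_1=o(s^2)$. By (9) and the Poincaré inequality, $\operatorname{tr}G$ has variance $o(1)$. With $X_0=P(H_1-\Sigma_n)P$, Gaussian integration by parts gives
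$$(X_0-E-i\eta s)\,\mathbb EG-\mathbb E[P\mathcal S(G)G]=P.$$
Combining these three facts,
$$\big\|\mathbb EG-(X_0-E-i\eta s-c_ks\alpha)^{-1}\big\|_1=o(1).$$
The inverse here has norm at most $1/(c_ks\operatorname{Im}\alpha)$. Consequently there is a deterministic subspace $\mathcal W'\subset\mathcal W$, of codimension $o(s)$, on which
$$\mathbb E\langle y,\mathcal Ly\rangle\le C(\eta/\epsilon_1)\|y\|^2.$$

For a unit vector $y$, (9) shows that $\langle y,\mathcal Ly\rangle$ is a Lipschitz function of the white noise, with constant at most $C2^n/(\eta\sqrt s)$. It therefore exceeds its mean by $\eta$ with probability at most $e^{-c's}$, where $c'=c'(\eta,n)>0$.

Let $\mathcal Y$ consist of the real and imaginary parts of the net from Lemma 5, and let $y'$ be the projection of $y$ on $\mathcal W'$. Since $|\mathcal Y|=e^{o(s)}$, with probability at least $1-e^{-c's/2}$ we have
$$\|\mathcal Ly'\|^2\le\langle y',\mathcal Ly'\rangle\le C\eta/\epsilon_1\qquad\text{for all }y\in\mathcal Y.$$
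By Bessel's inequality, only $o(s)$ eigenfunctions have a component of norm greater than $\eta$ in $\mathcal W\ominus\mathcal W'$. For all other eigenfunctions in the interval, (16) gives $|\langle u,y\rangle|\le C\sqrt{\eta/\epsilon_1}$ for every $y\in\mathcal Y$. Hence
$$|\langle u,\Psi(Pu)\rangle|\le C\sqrt{\eta/\epsilon_1},$$
with $C$ independent of $\eta$ and $n$.

We have $\|u-Pu\|\le\eta$. Replacing $k$ by the wave number of $u$ changes $Au$ by $o(1)$ in $L^2$, because $\|\nabla u\|\le CK$. By (15), these eigenfunctions are not bad if $\eta$ is small enough. The interval thus contains $o(s)$ bad eigenfunctions in expectation, a contradiction. The claim follows.

Apply the claim to $\lambda A$, $0<\lambda\le1$, for a basis attaining the supremum in the Proposition. The functions $\varphi_N(\lambda)=\int_Ue^{i\lambda Au_N}$ then satisfy
$$\mathbb E\Big[\mathbf 1_{\mathcal G}K^{-2}\sum_{K\le k_N\le LK}\big|\varphi_N'(\lambda)+\kappa\lambda\varphi_N(\lambda)\big|\Big]\to0.$$
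The left side is bounded uniformly in $\lambda$. Since $\varphi_N(0)=|U|$, integration over $\lambda\in[0,1]$ proves the Proposition. ∎

Two classical facts allow us to pass from potentials to a fixed cavity.

The first is that every polygon, with or without holes, is a limit of ergodic polygons. Kerckhoff, Masur and Smillie [17] proved that the flow on any compact translation surface is uniquely ergodic in almost every direction. Their Baire argument then applies as follows. For a continuous observable, take the infimum over $t$ of the $L^2$ distance between its time average over $[0,t]$ and its mean. This quantity is upper semicontinuous in the vertices. It is small for rational polygons with a large reflection group, and these are dense. Intersecting over a countable dense family of observables gives a dense $G_\delta$ of ergodic polygons.

The second is the homogenization theorem for small Dirichlet holes [18]. Let $W\ge0$ be constant on each of finitely many grid squares compactly contained in a bounded open set $O$, and zero elsewhere. Subdivide the squares into cells of side $\ell$. From each cell where $W>0$ remove the central disc of radius
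$$\exp\big(-2\pi/(W\ell^2)\big). \tag{17}$$
As $\ell\to0$, the Dirichlet resolvent of the perforated set, extended by zero, converges in norm to that of $-\Delta+W$ on $O$. The total perimeter of the discs tends to zero.

*Proof of the Theorem.* Enumerate the rational test operators as $A_1,A_2,\dots$. Say that a Dirichlet operator $-\Delta+W$ on an open set $O$ *passes the test $(j,M)$* if, for every real orthogonal eigenbasis normalized as in (1),
$$\frac1M\sum_{N\le M}\sum_{a\le j}\mathcal D_{A_a}(\psi_N)<\frac1j. \tag{18}$$
This condition is open under norm convergence of resolvents together with $L^1$ convergence of $\mathbf 1_O$. Indeed, the eigenvalues converge. Any choices of the first $M$ eigenfunctions have a subsequence converging in $L^2$ to the first $M$ members of an eigenbasis of the limit.

We construct decreasing connected open sets $\Omega_j$ and increasing connected open sets $U_j\Subset\Omega_j$. Let $U_0$ contain all points of $\Omega_0$ at distance at least $\varepsilon$ from its boundary.

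At step $j$, choose an ergodic polygon with $U_{j-1}\Subset Q\Subset\Omega_{j-1}$, and a disc $B\Subset Q\setminus\overline{U_{j-1}}$. Take $|\Omega_{j-1}\setminus Q|$, $|B|$ and $1/L$ small in terms of $j$. Apply the Proposition, after rescaling $Q$ to unit area, with $U$ filling almost all of $Q\setminus\overline B$.

Let $M_j$ be the number of levels with wave number at most $LK$. By Weyl's law and the bound on the potential, the fraction of them below $K$ is $O(L^{-2})$. For large $K$ we thus obtain $M_j\ge j$ and a bounded potential $W\ge0$, supported in $B$, for which the left side of (18) on $Q$ is less than $1/2j$.

As $t\to\infty$, the operator $-\Delta+W+t\mathbf 1_{\Omega_{j-1}\setminus Q}$ on $\Omega_{j-1}$ converges in the norm resolvent sense to $-\Delta+W$ on $Q$. This follows from monotone convergence of forms and compactness. Normalizing and averaging over $\Omega_{j-1}$ instead of $Q$ changes $\mathcal D_A$ by at most $C_A|\Omega_{j-1}\setminus Q|/|Q|$. So for large $t$ this operator passes the test $(j,M_j)$.

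Approximate its potential, boundedly and almost everywhere, by nonnegative step functions compactly supported in $\Omega_{j-1}\setminus\overline{U_{j-1}}$. The resolvents again converge in norm, so a close approximation passes the test. Now apply (17). We obtain finitely many disjoint closed discs in $\Omega_{j-1}\setminus\overline{U_{j-1}}$, of total perimeter less than $2^{-j}\varepsilon$. Their complement $\Omega_j$ in $\Omega_{j-1}$ is connected, and its Dirichlet Laplacian passes the test.

Finally choose a connected $U_j\Subset\Omega_j$ containing $\overline{U_{j-1}}$ and all points of $\Omega_j$ at distance at least $1/j$ from $\partial\Omega_j$. Resolvents converge in norm under exhaustion from inside and are monotone in the domain. We can therefore take $U_j$ so large that the Laplacian of every open set between $U_j$ and $\Omega_j$ passes the test $(j,M_j)$.

Put $\Omega=\bigcup_jU_j$. This set is connected, and it is the complement in $\Omega_0$ of the closure of all the discs. Since $U_j\subset\Omega\subset\Omega_j$, its Laplacian passes every test.

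By (18), all but $M_j/\sqrt j$ of the levels $N\le M_j$ satisfy $\sum_{a\le j}\mathcal D_{A_a}(\psi_N)\le1/\sqrt j$. Discard also the levels $N\le\sqrt{M_j}$. The union over $j$ of the remaining levels has upper density one, and Lemma 1 applies along it. Since $\aleph_N/N$ is bounded, (2) follows. ∎

The result carries over directly to the three-dimensional spectrum. The field $E_z$ of the mode $(N,p)$ has $\aleph_N$ nodal domains on every cross-section where it does not vanish identically, and $(p+1)\aleph_N$ in the whole cavity. There are at least $ck_{M_j}^3$ TM modes with total wave number below $k_{M_j}$, and each $N$ occurs in at most $Ck_{M_j}$ of them. Hence the mean of $|\aleph_N/N-\nu|$ over these modes also tends to zero.

In summary, we have constructed, from any cross-section, a fixed cavity whose individual TM modes obey the nodal domain law with the exact constant $\nu$, along a set of levels of upper density one. This applies in particular to the rough half-circle of [4], where the ratio was estimated from a fit with an uncertainty of about 50%. By enlarging $U_0$, any finite number of resonances can be kept arbitrarily close to those of the original cavity. The theorem does not cover the cavity without rods, and it does not assert convergence along all levels or give a rate. The decimal value $\nu\simeq0.0589$ remains a numerical result of [6].
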